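\documentclass[a4paper,11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip,hyperref}
\swapnumbers
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{claim}[equation]{Claim}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IN}{\mathbb{N}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\md}{\mathrm{mid}}
\DeclareMathOperator{\rms}{rms}
\newcommand{\hXi}{\textup{\textsf{h}}\Xi}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
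\newcommand{\unit}[1]{\langle #1\rangle}
\newcommand{\Kron}{\mathop{\boxtimes}\nolimits}

\title{The hypercomputant and the exponent of matrix multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that at least one of the following two statements is true.
Either the exponent of matrix multiplication satisfies $\omega\geq 3/\sqrt2>2.12$,
or there is an $\varepsilon>0$ such that the width exponents of the hypercomputant satisfy
$\xi_d=O(d^{1-\varepsilon})$ and the satisfying assignments of a 3-CNF formula with $m$ clauses
can be counted in time $2^{O(m^{1-\varepsilon})}$.
In particular, the weak exponential time hypothesis implies that $\omega=2$ is false.
The link is an inequality between five modes in the asymptotic spectrum of tensors.
For small $\omega$ this inequality forces a Poincar\'e inequality on sparse graphs,
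which we convert into a decomposition of Kronecker products.
\end{abstract}

{\footnotesize\textbf{Keywords:} Kronecker product, hypercomputant, exponent of matrix multiplication,
asymptotic spectrum, algebraic branching program, nonlinear spectral gap}

\section{Introduction}

The hypercomputant $\hXi_{n,d}$ is the Kronecker square of the product of $d$ generic $n\times n$ matrices.
Ikenmeyer \cite{Ike26} shows that it is complete for $\mathrm{VNP}$ and $\mathrm{VW}[1]$, and he measures its
algebraic branching program width by the exponents $\xi_d=\limsup_n\log_n w(\hXi_{n,d})$.
He proves that $\xi_d$ grows linearly in the noncommutative and in the monotone setting,
and leaves the growth over $\IC$ open.
The hypercomputant is a sum of $d!$ tensor networks of bounded degree.
Since the refutation of the exponential time hypothesis \cite{Ope26b,Ant26}, such networks can be contracted with
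exponent $O(d/\sqrt{\log d})$, see \cite[Thm~27]{Gas26}.
We are not aware of any larger saving.

The Kronecker product is also the main tool for studying the exponent $\omega$ of matrix multiplication.
One has $2\leq\omega\leq 9/4$ \cite{Ope26a}, and it is an old conjecture that $\omega=2$.
We show that the two problems constrain each other.

\begin{theorem}\label{thm:main}
If $\omega<3/\sqrt2$ over $\IC$, then there is an $\varepsilon>0$ such that the following holds.
\begin{enumerate}
\item $w(\hXi_{n,d})\leq d!\,(2n)^{O(d^{1-\varepsilon})}$ for all $n$ and $d$. In particular, $\xi_d=O(d^{1-\varepsilon})$.
\item The satisfying assignments of a 3-CNF formula with $m$ clauses can be counted
deterministically in time $2^{O(m^{1-\varepsilon})}$.
\end{enumerate}
\end{theorem}

\emph{Weak ETH} says that for no $\varepsilon>0$ can 3-SAT on $n$ variables be solved in time $O(2^{n^{1-\varepsilon}})$.
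It is not affected by the recent algorithms. It is equivalent to the same statement with the size of the formula in place of $n$,
and so is its counting version, see \cite[Cor.~2.3]{BDF26}.

\begin{corollary}\label{cor:main}
Each of the following implies $3/\sqrt2\leq\omega\leq9/4$:
Weak ETH, its counting version, and the statement $\limsup_d\log_d\xi_d=1$.
\end{corollary}

We do not decide whether $\omega<3/\sqrt2$, so we obtain neither the lower bound nor the algorithm unconditionally.
To our knowledge, no lower bound $\omega>2$ had been derived from a hypothesis about satisfiability.
The closest results are the following.
The set cover conjecture contradicts the asymptotic rank conjecture \cite{BK24,Pra24},
but the latter is a statement about tensors far more general than matrix multiplication.
Weak ETH rules out Boolean circuits of linear size for the cyclic shift \cite{Tom26}.
The exponential hardness of the permanent rules out that circuit size is submultiplicative under Kronecker products \cite{BCK26}.

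Every point of the asymptotic spectrum defines a metric on the modes, and these metrics are known to be nonpositively curved.
In \S\ref{sec:spectral} we prove that they also satisfy an inequality between five points that involves $\omega$.
For $\omega<3/\sqrt2$ it excludes three half-planes glued along a line.
In \S\ref{sec:poincare} we show that spaces without this configuration satisfy a Poincar\'e inequality on sparse graphs.
Whether this holds in all spaces of nonpositive curvature is a well-known question, see \cite{MN15}.
In \S\ref{sec:merging} we place the modes of a tensor on the edges of such a graph and merge either rows or columns.
The algorithm of \cite{Ant26}, as presented in \cite[\S3]{Gas26}, makes this choice on a full grid, which halves the logarithm of
the number of modes at each step. Sparse graphs make the steps much smaller, and this is the source of the polynomial saving.
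Theorem~\ref{thm:main} is proved in \S\ref{sec:conclusion}.

\section{Preliminaries}\label{sec:prelim}

We work over $\IC$, logarithms are binary, and $\rms$ denotes the root mean square of a finite family of numbers.

\subsection{Tensors}

A tensor on a finite set $V$ of \emph{modes} is an element of a space $\bigotimes_{v\in V}U_v$.
We write $T\leq T'$ if $T$ is a restriction of $T'$, i.e., the image of $T'$ under linear maps at the modes.
The Kronecker product $\boxtimes$ and the direct sum $\oplus$ are taken mode by mode.
For $S\subseteq V$, let $\rk_S(T)$ be the rank of the flattening of $T$ between $S$ and $V\setminus S$.
Let $\unit n_S=\sum_{i=1}^n\bigotimes_{v\in S}e_i$, with one-dimensional spaces outside $S$, and let $\unit n=\unit n_V$.

A \emph{graph} $G$ on $V$ assigns a weight $G(uv)\in\IN$ to each pair of distinct modes. Its tensor is
\[
T_G=\Kron_{uv}\unit{2^{G(uv)}}_{\{u,v\}}.
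\]
We have $T_{G+H}=T_G\boxtimes T_H$, and $\log\rk_S(T_G)$ is the weight of the edges that leave $S$.
Triangles give matrix multiplication tensors. We use two standard restrictions.
First, $T_G\leq T_{G'}$ if $G'$ arises from $G$ by replacing an edge with a path whose edges have the same weight.
Second, every $T\neq0$ is a restriction of the tensor of a \emph{star}, which joins a center
to each other mode $v$ with weight $\lceil\log\rk_v(T)\rceil$.
The center can be any mode, including an additional one at which $T$ has a one-dimensional space.

\subsection{Spectral metrics}

A \emph{spectral point} is a map $F$ from the tensors on $V$ to $\mathbb R_{\geq0}$ that is monotone under $\leq$,
additive under $\oplus$, multiplicative under $\boxtimes$, and has $F(\unit1)=1$.
Spectral points are subadditive under sums and monotone under degenerations, and they form a compact space.
Strassen's duality theorem \cite{Str88}, see also \cite{CVZ23}, states that $F(T)\leq F(T')$ for all $F$ implies
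$T^{\boxtimes p}\leq\unit{2^{o(p)}}\boxtimes T'^{\boxtimes p}$.

By monotonicity and multiplicativity, $F(\unit n_S)=n^{g(S)}$ for a number $g(S)\in[0,1]$, which increases with $S$.
The pseudometric $\mu(u,v)=g(\{u,v\})$, $\mu(u,u)=0$, is called a \emph{spectral metric} on $V$.
Note that
\[
\log F(T_G)=\mu(G):=\textstyle\sum_{uv}G(uv)\,\mu(u,v).
\]
Doubling a mode gives again a spectral metric, so the modes in the inequalities below need not be distinct.
Duality applied to a direct sum takes the following form.

\begin{theorem}[Strassen]\label{thm:duality}
Let $G,G_1,\ldots,G_r$ be graphs on $V$ and $c,c_1,\ldots,c_r\in\IN$.
Assume that $\mu(G)+c\leq\max_i(\mu(G_i)+c_i)$ for all spectral metrics $\mu$ on $V$.
Then $T_{pG}\boxtimes\unit{2^{pc}}$ is a sum of $r^p2^{o(p)}$ restrictions of tensors of the form
$T_{G_{i_1}+\cdots+G_{i_p}}\boxtimes\unit{2^{c_{i_1}+\cdots+c_{i_p}}}$.
\end{theorem}

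\begin{theorem}[Four-point inequality]\label{thm:fourpoint}
Every spectral metric satisfies
\[
\mu(p,p')^2+\mu(q,q')^2\ \leq\ \mu(p,q)^2+\mu(q,p')^2+\mu(p',q')^2+\mu(q',p)^2 .
\]
\end{theorem}

Theorem~\ref{thm:fourpoint} is the only recent result on which the proof of Theorem~\ref{thm:main} depends.
It is a special case of the theorem that spectral metrics are distance matrices of points in CAT(0) spaces,
see \cite[\S4]{Ana26} and the references there, where they are called spectral price matrices.
For the related decompositions of two crossing edges see \cite[Lemmas 8 and 15]{Gas26}.

\subsection{Hadamard spaces}

A Hadamard space is a complete CAT(0) space \cite{BH99}.
We write $|pq|$ for distances and $\md(p,q)$ for midpoints. One has
\begin{align}
4\,|\md(p,p')\,\md(q,q')|^2&\leq|pq|^2+|qp'|^2+|p'q'|^2+|q'p|^2-|pp'|^2-|qq'|^2,\label{eq:euler}\\
2\,|\md(p,q)\,\md(p',q')|&\leq|pp'|+|qq'|.\label{eq:convex}
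\end{align}
In particular the four-point inequality holds.
Conversely, every geodesic space that satisfies the four-point inequality is CAT(0) \cite{BN08}.
If a median of a triangle has the same length as in the Euclidean comparison triangle, then the triangle is flat,
i.e., its convex hull is isometric to that of the comparison triangle \cite[II.2.9, II.2.10]{BH99}.

For a map $f$ from a finite set $\Omega$ to a Hadamard space and a symmetric stochastic matrix $P$ on $\Omega$,
let $E_P(f)=\IE\,|f(x)f(x')|^2$, where $x$ is uniform and $x'$ is one step of $P$ from $x$.

\begin{theorem}[Metric Markov cotype, {\cite[Thm~1.5]{MN13}}]\label{thm:cotype}
There is an absolute constant $C$ such that for all $f$, $P$ and $\tau\geq1$ there is a map $\tilde f$
from $\Omega$ to the same Hadamard space with
\[
\IE\,|f(x)\tilde f(x)|^2+\tau E_P(\tilde f)\ \leq\ \frac C\tau\sum_{t=1}^\tau E_{P^t}(f).
\]
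\end{theorem}

\section{A five-point inequality}\label{sec:spectral}

In this section we relate $\omega$ to the geometry of spectral metrics.
The degeneration in the first proof adapts the use of quadratic weights in \cite{Ope26a}.

\begin{lemma}\label{lem:submodular}
If $S\cap S'=\{a,b\}$ with $a\neq b$, then $g(S\cup S')+\mu(a,b)\leq g(S)+g(S')$.
\end{lemma}
\begin{proof}
Let $k=|V|-2$, which we may assume to be positive, and let $q=(2k+1)n$.
The tensor $\Sigma=\sum\bigotimes_ve_{t_v}$, summed over all $t\in(\mathbb Z/q)^V$ with $\sum_vt_v=0$, is a restriction of $\unit q$
by the Fourier transform. Consider $\unit n_S\boxtimes\unit n_{S'}\boxtimes\Sigma$.
Call the indices of the first two factors $x,y\in\mathbb Z/n$, and let $c\in\{0,\ldots,n-1\}$ represent $y-x$.
Both $a$ and $b$ see $c$.

We substitute new indices in $\{0,\ldots,n-1\}$ for the $t_v$. We put $t_i=2c_i$ at each mode $i\neq a,b$, and $t_a=u-2kc$, and $t_b=-u'$.
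Basis vectors that are not of this form are mapped to zero.
By the choice of $q$, the surviving terms are those that satisfy
\[
u-u'+2\textstyle\sum_i(c_i-c)=0\quad\text{in }\mathbb Z .
\]
Now multiply by $\epsilon^{c_i^2}$ at $i$, by $\epsilon^{cu-kc^2}$ at $a$, and by $\epsilon^{-cu'}$ at $b$.
On a surviving term the total exponent is
\[
\textstyle\sum_ic_i^2-kc^2-2c\sum_i(c_i-c)=\sum_i(c_i-c)^2 .
\]
As $\epsilon\to0$, only the terms with $c_i=c$ for all $i$ remain, and these have $u=u'$.
Every mode sees $c$, so the modes of $S'$ can replace $y$ with $x$.
The limit is therefore isomorphic to $\unit n\boxtimes\unit n_{S\cup S'}\boxtimes\unit n_{\{a,b\}}$. We apply $F$ and obtain
\[
n^{1+g(S\cup S')+\mu(a,b)}\leq(2k+1)\,n^{1+g(S)+g(S')}.
\]
Let $n\to\infty$.
\end{proof}

\begin{proposition}\label{pro:fivepoint}
Every spectral metric satisfies
\begin{equation}\label{eq:fivepoint}
\frac2\omega\sum_{1\leq i<j\leq3}\mu(p_i,p_j)+\mu(a,b)\ \leq\ \sum_{i=1}^3\big(\mu(a,p_i)+\mu(b,p_i)\big).
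\end{equation}
\end{proposition}
\begin{proof}
The $n\times n$ matrix multiplication tensor has rank $n^{\omega+o(1)}$, and it degenerates to a unit tensor of size
at least $3n^2/4$ \cite{Str87}. Hence any three modes satisfy
\[
2\,g(\{u,v,w\})\ \leq\ \mu(u,v)+\mu(v,w)+\mu(u,w)\ \leq\ \omega\,g(\{u,v,w\}).
\]
We use the right inequality, then Lemma~\ref{lem:submodular} twice, and then the left inequality:
\begin{align*}
\frac2\omega\sum_{i<j}\mu(p_i,p_j)&\leq2\,g(\{a,b,p_1,p_2,p_3\})
\leq2\sum_ig(\{a,b,p_i\})-4\mu(a,b)\\
&\leq\sum_i\big(\mu(a,p_i)+\mu(b,p_i)\big)-\mu(a,b).\qedhere
\end{align*}
\end{proof}

We call a Hadamard space \emph{admissible} if \eqref{eq:fivepoint} holds for any five of its points.
Since \eqref{eq:fivepoint} has to hold for midpoints as well, we include a proof that these can be added inside the spectrum.

\begin{proposition}\label{pro:embedding}
For every spectral metric $\mu$ on $V$ there is a distance preserving map from $V$ to an admissible Hadamard space.
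\end{proposition}
\begin{proof}
Let $a,b\in V$ be distinct. We first extend $\mu$ to a spectral metric on $V\cup\{o\}$ in which $o$ is a midpoint of $a$ and $b$.
Assume that this is impossible. By compactness there are $\delta>0$ and $K\in\IN$ such that all spectral metrics $\nu$ on $V\cup\{o\}$ satisfy
\[
2\max\{\nu(a,o),\nu(b,o)\}-\nu(a,b)+K\max_e|\nu(e)-\mu(e)|\ \geq\ \delta,
\]
where $e$ runs over the pairs in $V$. Let $s$ be a large integer and $t=Ks$.
Write $[e]$ for a single edge and $\mathbf1$ for the complete graph on $V$. Then
\[
\nu\big(s[ab]+t\mathbf1\big)+t+\lfloor s\delta\rfloor-1\ \leq\
\max_{x\in\{a,b\},\,e,\,\pm}\Big(\nu\big(2s[xo]+t\mathbf1\pm t[e]\big)+t\mp\lfloor t\mu(e)\rfloor\Big).
\]
The number $r$ of terms in the maximum does not depend on $s$.
We apply Theorem~\ref{thm:duality} and then remove the mode $o$ by summing its coordinates.
In each summand the edges $ao$ and $bo$ have total weight $2sp$.
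We absorb $o$ into the other end of the heavier edge, which leaves weight at most $sp$ between $a$ and $b$.
Let $F$ be a spectral point on $V$ with metric $\mu$, and put $\lambda=\mu(s[ab]+t\mathbf1)+t$.
Each summand has $\log F\leq p(\lambda+1)$, while their sum has $\log F=p(\lambda+\lfloor s\delta\rfloor-1)$.
Hence $\lfloor s\delta\rfloor\leq2+\log r$, which is false for large $s$.

We now add midpoints one at a time, so that every pair eventually has one.
We identify points at distance zero and take the completion.
It satisfies \eqref{eq:fivepoint} and the four-point inequality.
By the latter, the approximate midpoints of two points form a Cauchy sequence.
So the space is geodesic, and hence Hadamard by \cite{BN08}.
\end{proof}

\section{Poincar\'e inequalities}\label{sec:poincare}

From now on we assume that $\omega<3/\sqrt2$. In this section $\cM$ is an arbitrary admissible space.

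Let $A=\IF_2^m$. We call the entries of $x\in A^k$ \emph{registers}.
For independent uniform $x,x'\in A^k$ and $I\subseteq\{1,\ldots,k\}$, let $x^I$ arise from $x$ by taking the registers in $I$ from $x'$.
For $f:A^k\to\cM$ and a list $\cG$ of permutations of $A^k$ we define
\[
E_t(f)=\IE\,|f(x)f(x^{\{1,\ldots,t\}})|^2,\qquad E_\cG(f)=\sum_{\sigma\in\cG}\IE\,|f(x)f(\sigma x)|^2 .
\]
For each $m$ we fix a bounded number of permutations of $A$ that generate an expander graph in the usual sense,
with a spectral gap that is independent of $m$, see \cite{HLW06}.
Let $\cG_m$ consist of these permutations, acting on the first register of $A^9$, and of the group $\GL_9(\IF_2)$, acting on the nine registers.
The size of $\cG_m$ is bounded.

\subsection{A strict gain}

If $f$ is invariant under permuting registers, then the four-point inequality gives $E_9\leq9E_1$.
The next lemma shows that equality would produce three half-planes glued along a line.

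\begin{lemma}\label{lem:gain}
There are $0<\theta<1$ and $K$ such that for all $m$, all admissible $\cM$ and all $f:A^9\to\cM$,
\[
E_9(f)\leq(9-\theta)\,E_1(f)+K\,E_{\cG_m}(f).
\]
\end{lemma}
\begin{proof}
Otherwise, after rescaling, there is a sequence of triples $(m,\cM,f)$ with
\[
E_9=9,\qquad E_1\leq1+o(1),\qquad E_{\cG_m}=o(1).
\]
For random numbers or random points we write $\approx$ if their distance tends to zero in probability.

\emph{Distances.}
Since $\cG_m$ contains all permutations of the registers, $\IE\,|f(x)f(x^I)|^2=E_{|I|}+o(1)$.
For disjoint $I,J$, the four-point inequality for the images of $x,x^I,x^{I\cup J},x^J$ gives
$E_{|I|+|J|}\leq E_{|I|}+E_{|J|}+o(1)$. Therefore $E_t=t+o(1)$ for all $t\leq9$.

Consider the real function $(x,x')\mapsto|f(x)f(x^I)|$ on $A^{18}$.
If we apply one of the expander permutations to one of the $18$ registers, then this function changes by $o(1)$ in $L^2$.
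A Cartesian product of $18$ expanders is an expander, so the variance of the function tends to zero. Hence
\begin{equation}\label{eq:distances}
|f(x)f(x^I)|^2\approx|I|.
\end{equation}

\emph{Midpoints.}
For independent uniform $u,u'\in A^8$ and $y\in A$, put $Z(u,u')=\md(f(u,y),f(u',y))$.
The $\sigma\in\GL_{16}(\IF_2)$ with $Z(\sigma(u,u'))\approx Z(u,u')$ form a subgroup, because every $\sigma$ preserves the uniform distribution.
By \eqref{eq:convex}, this subgroup contains $\GL_8\times\GL_8$.
It also contains the exchange of the $i$-th registers of $u$ and $u'$.
Indeed, by \eqref{eq:distances} the four points involved form a quadrilateral with squared sides $\approx1,7,1,7$ and squared diagonals $\approx8,8$,
so \eqref{eq:euler} applies.
Thus the subgroup contains all permutation matrices and a transvection, and it equals $\GL_{16}(\IF_2)$.
For independent uniform $u_1,u_2$ and $u_3=u_1+u_2$ we conclude that
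\begin{equation}\label{eq:star}
Z(u_1,u_2)\approx Z(u_1,u_3)\approx Z(u_2,u_3).
\end{equation}

\emph{Five points.}
Let $y,y'$ be independent, and put $q_i=f(u_i,y)$ and $q_i'=f(u_i,y')$.
The $u_i$ are pairwise independent, so \eqref{eq:distances} applies to every pair of these six points,
and \eqref{eq:star} holds for $y$ and for $y'$.
For each member of the sequence we choose a sample at which these finitely many relations hold up to $o(1)$,
and we pass to an ultralimit of the spaces. It is again an admissible Hadamard space \cite[II.3.10]{BH99}.
In it we have, for all $i\neq j$,
\[
|q_iq_j|=|q_i'q_j'|=\sqrt8,\qquad|q_iq_i'|=1,\qquad|q_iq_j'|=3,
\]
and the points $a=\md(q_i,q_j)$ and $b=\md(q_i',q_j')$ do not depend on $i$ and $j$.
Let $p_i=\md(q_i,q_i')$. By \eqref{eq:convex},
\[
|ap_i|\leq3/2\quad\text{and}\quad|bp_i|\leq3/2 .
\]
By \eqref{eq:euler}, the two diagonals of the quadrilateral $q_i,q_j,q_j',q_i'$ have the same midpoint.
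So each triangle formed by three of its vertices has a median of Euclidean length $3/2$, and is flat.
This gives $|aq_i'|^2=|bq_i|^2=3$ and $|p_iq_j|^2=33/4$.
The four-point inequalities for $q_i,a,b,q_i'$ and for $q_i,p_i,p_j,q_j$ now read
\[
3+3\leq2+|ab|^2+2+1,\qquad\tfrac{33}4+\tfrac{33}4\leq\tfrac14+|p_ip_j|^2+\tfrac14+8 .
\]
Hence $|ab|\geq1$ and $|p_ip_j|\geq\sqrt8$.
Then \eqref{eq:fivepoint} gives $\frac2\omega\cdot3\sqrt8+1\leq9$, i.e., $\omega\geq3/\sqrt2$. This is a contradiction.
\end{proof}

\subsection{Sparse graphs}

\begin{proposition}\label{pro:expanders}
For every $\delta>0$ there are $k\geq9$ and $1\leq\gamma\leq\delta k$ with the following property.
For every sufficiently large power of two $d$ there is a regular bipartite multigraph with $d$ edges and $N$ vertices on each side,
where $N\geq d^{1-3/k}$ is a power of two, such that
\begin{equation}\label{eq:poincare}
\IE_{i,i'}\,|r_ir_{i'}|^2\ \leq\ \gamma\ \IE_{\textup{edges }(i,j)}\,|r_ic_j|^2
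\end{equation}
for all points $r_1,\ldots,r_N,c_1,\ldots,c_N$ of any admissible space.
\end{proposition}
\begin{proof}
Let $k=9^\ell$ and $\Gamma=(9-\theta)^\ell$, and let $f:A^k\to\cM$.
For each $i<\ell$ we apply Lemma~\ref{lem:gain} with $A^{9^i}$ in place of $A$ to the first $9^{i+1}$ registers,
and we average over the other registers. Chaining these inequalities gives
\[
E_k(f)\leq\Gamma E_1(f)+K'E_P(f).
\]
Here $P$ applies a random member of a list $\cG$ of permutations of $A^k$.
We close $\cG$ under inverses and pad it with identities, so that $|\cG|$ is a power of two.
The numbers $K'$ and $|\cG|$ depend only on $\ell$.

Let $\tau\geq K'$ be a power of two and $\bar E=\frac1\tau\sum_{t\leq\tau}E_{P^t}$.
We apply the last inequality to the map $\tilde f$ of Theorem~\ref{thm:cotype}, and return to $f$ with the triangle inequality.
This gives
\begin{equation}\label{eq:smoothed}
E_k(f)\leq C'\,\Gamma\,\big(E_1(f)+\bar E(f)\big)
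\end{equation}
with an absolute constant $C'$.

Take two copies of $A^k$ as vertices. A \emph{label} consists of two bits, some $z\in A$, a number $t\leq\tau$,
and $\sigma_1,\ldots,\sigma_\tau\in\cG$. Depending on the bits, the label stands for the identity (two cases),
for adding $z$ to the first register, or for $\sigma_t\cdots\sigma_1$.
Join each left vertex to its image under each label. This graph is regular of degree $2^{m+O_\ell(1)}$, a power of two.

Let $Y$ be the expectation on the right-hand side of \eqref{eq:poincare}.
Half of the labels are the identity, so $\IE_i|r_ic_i|^2\leq2Y$, and therefore $\IE_{\text{edges}}|r_ir_j|^2\leq6Y$.
Thus $E_1(r)+\bar E(r)\leq24Y$, and \eqref{eq:smoothed} gives \eqref{eq:poincare} with $\gamma=24C'\Gamma$.
For large $\ell$ we have $\gamma\leq\delta k$.

Given $d$, take $m=\lfloor\log d/(k+2)\rfloor$ and $N=2^{km}$.
For large $d$ we have $N\geq d^{1-3/k}$, and $d/N\geq2^{2m}$ is a multiple of the degree.
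We repeat all edges equally often to obtain $d$ edges.
\end{proof}

\section{Merging modes}\label{sec:merging}

In this section we write a Kronecker product as a sum of few tensors, each of which has small ranks along some partition of the modes.
The partition depends on the summand. All partitions have parts of equal size.

For a partition $\cP$ of $V$ into $N$ parts, the \emph{load} of $T\neq0$ is
\[
\|T\|_\cP=N\cdot\rms_{S\in\cP}\log\rk_S(T)\ \geq\ \sum_{S\in\cP}\log\rk_S(T).
\]
We set $\|0\|_\cP=0$. We write $\|T\|$ for the partition into single modes, and $\|G\|=\|T_G\|$.
The load is monotone under $\leq$ and subadditive under $\boxtimes$.
By the Cauchy--Schwarz inequality it does not increase when $\cP$ is coarsened.

\begin{definition}\label{def:mergeable}
Let $\eta\leq1$ and $s\leq B$. The pair $(d,N)$ is \emph{$(\eta,s,B)$-mergeable} if the following holds for all $M$ and $W$.
Let $T_{b,i}$, $1\leq b\leq M$, $1\leq i\leq s$, be tensors on $d$ modes with $\|T_{b,i}\|\leq W$.
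Then $\Kron_{b,i}T_{b,i}$ is a sum of at most $(W+2)^{BM}$ tensors of the form $\Kron_bT_b$.
Here $T_b$ lies in the same space as the \emph{block} $\Kron_iT_{b,i}$, and for each summand there is a partition $\cP$ into $N$ parts with
\[
\rms_b\|T_b\|_\cP\ \leq\ \eta\,s\,\rms_{b,i}\|T_{b,i}\|+B .
\]
\end{definition}

The point of the definition is that all blocks of a summand share the same partition.
If each block is a restriction of another tensor, then it suffices to decompose the product of those tensors,
because the restrictions can be applied to every summand block by block.
In particular, we can project onto the smallest spaces that contain the $T_{b,i}$, and thus assume that $\|T_b\|\leq sW$.

\begin{claim}\label{cla:composition}
If $(d,N)$ is $(\eta_1,s_1,B_1)$-mergeable and $(N,N')$ is $(\eta_2,s_2,B_2)$-mergeable,
then $(d,N')$ is $(\eta_1\eta_2,\ s_1s_2,\ s_2B_1+s_1B_2)$-mergeable.
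\end{claim}
\begin{proof}
Apply the first assumption to $Ms_2$ blocks of $s_1$ tensors each.
In every summand regard the parts of $\cP$ as modes, and apply the second assumption to $M$ blocks of $s_2$ tensors each.
For the number of summands use $s_1W+2\leq(W+2)^{s_1}$.
\end{proof}

\subsection{Rows or columns}

\begin{lemma}\label{lem:round}
If a graph as in Proposition~\ref{pro:expanders} has $d$ edges and $N$ vertices on each side,
then $(d,N)$ is $(1-\frac1{120\gamma},s,B)$-mergeable for some $s$ and $B$.
\end{lemma}
\begin{proof}
Identify the $d$ modes with the edges of the graph.
The left ends partition the modes into $N$ \emph{rows}, and the right ends partition them into $N$ \emph{columns}.
Add a mode $r_i$ for each row, a mode $c_j$ for each column, and one more mode $o$.
For an original mode $v$, let $r(v)$ and $c(v)$ be the modes of its row and its column.
Let $t=\lceil12\gamma\rceil+1\leq14\gamma$ and $s=tN$.
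Put $z_i=r_i$ for $i\leq N$, and $z_i=o$ for $N<i\leq s$.
The $z_i$ will be the centers of the stars.

\emph{An inequality.}
For a spectral metric $\mu$ on all these modes let
\[
Q^2=\IE_v\big[\mu(v,r(v))^2+\mu(r(v),o)^2+\mu(v,c(v))^2+\mu(c(v),o)^2\big].
\]
We claim that
\begin{equation}\label{eq:kappa}
\rms_{i,v}\mu(v,z_i)\leq\kappa\,Q,\qquad\kappa=1-\tfrac1{112\gamma}.
\end{equation}
Let $x,y,\alpha,\beta$ be the root mean squares over $v$ of $\mu(v,o)$, $\mu(r(v),c(v))$, $\mu(v,r(v))$, $\mu(v,c(v))$, respectively.
Theorem~\ref{thm:fourpoint} gives $x^2\leq Q^2-y^2$.
From $\alpha\leq\beta+y$ and $\alpha^2+\beta^2\leq Q^2$ we get $\alpha\leq Q/\sqrt2+y/2$.
By Proposition~\ref{pro:embedding} and \eqref{eq:poincare},
\[
\IE_{v,\,i\leq N}\,\mu(v,r_i)^2\leq(\alpha+\sqrt\gamma\,y)^2\leq\big(Q/\sqrt2+2\sqrt\gamma\,y\big)^2\leq\tfrac34Q^2+12\gamma y^2 .
\]
Hence the square of the left-hand side of \eqref{eq:kappa} is at most
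\[
(1-\tfrac1t)(Q^2-y^2)+\tfrac1t\big(\tfrac34Q^2+12\gamma y^2\big)\leq\big(1-\tfrac1{4t}\big)Q^2\leq\kappa^2Q^2 .
\]

\emph{Two families of graphs.}
For $l\in\IN^{s\times d}$, let $G_l$ be the sum of the edges $z_iv$ with weights $l_{i,v}$, and let $|l|=sd\cdot\rms l$.
By \eqref{eq:kappa} and Cauchy--Schwarz, $\mu(G_l)\leq\kappa|l|Q$.

A vector $H\in\IN^{4d}$ assigns weights to the $4d$ edges that appear in the definition of $Q$.
We regard it as a graph and put $|H|=(d\sum_eH_e^2)^{1/2}$.
Over the real vectors with $|H|\leq1$, the maximum of $\mu(H)$ is $Q$.

Let $T$ be a restriction of $T_H$ with one-dimensional spaces at the added modes.
To bound the rank of $T$ at the $i$-th row, cut $H$ around this row together with $r_i$.
Only the edges $r(v)o$ and $vc(v)$ with $v$ in the row are cut.
For a column, the edges $c(v)o$ and $vr(v)$ are cut instead.
By Cauchy--Schwarz,
\begin{equation}\label{eq:rowscolumns}
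\|T\|_*:=\big(\tfrac12\|T\|_{\text{rows}}^2+\tfrac12\|T\|_{\text{columns}}^2\big)^{1/2}\leq|H| .
\end{equation}

\emph{Duality.}
In the rest of the proof, implied constants depend only on $d$ and $s$.
Let $\Lambda$ be large, and let $\cH$ be the set of the $\Lambda^{O(1)}$ integer vectors $H$ with $|H|\leq\kappa\Lambda+2d$.
By rounding up the real maximizer we see that $\mu(G_l)\leq\max_{H\in\cH}\mu(H)$ for all $\mu$ and all $l$ with $|l|\leq\Lambda$.
There are finitely many such $l$. So by Theorem~\ref{thm:duality} there is a $p_0$ such that for each of them, and for $p=p_0$,
the tensor $T_{pG_l}$ is a sum of at most $(2|\cH|)^p$ restrictions of tensors $T_H$ with $|H|\leq p(\kappa\Lambda+2d)$.
Taking Kronecker powers, the same holds for all multiples $p$ of $p_0$.

Now consider a block $\Kron_iT_{b,i}$, and let $\rho_b=\rms_i\|T_{b,i}\|$.
Using stars with centers $z_i$, it is a restriction of $T_{G_{l'}}$ with $|l'|\leq s\rho_b+sd$.
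Let $p$ be the least positive multiple of $p_0$ with $|l'|/p\leq\Lambda-sd$, and let $l=\lceil l'/p\rceil$.
Then $|l|\leq\Lambda$, and the block is a restriction of $T_{pG_l}$.
We decompose it as above and add up the summands that belong to the same $H$.
This leaves $(p\Lambda)^{O(1)}$ tensors $T_b$.
Adding up increases the logarithm of each rank by at most $p\log(2|\cH|)$, so by \eqref{eq:rowscolumns}
\[
\|T_b\|_*\leq p\big(\kappa\Lambda+O(\log\Lambda)\big)\leq\big(1-\tfrac1{120\gamma}\big)s\rho_b+B,
\]
if first $\Lambda$ and then $B$ are chosen large enough.
Finally we expand the Kronecker product of the $M$ blocks.
In each summand we choose rows or columns, whichever gives the smaller value of $\rms_b\|T_b\|_\cP$.
This value is at most $\rms_b\|T_b\|_*$.
\end{proof}

\begin{corollary}\label{cor:base}
There is an $h_0\geq2$ such that $(h_0^2,h_0)$ is $(\frac1{560},s,B)$-mergeable for some $s$ and $B$.
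\end{corollary}
\begin{proof}
Start with $d=h_0^2$ for a large power of two $h_0$.
Apply Lemma~\ref{lem:round} $\lfloor k/6\rfloor$ times and compose by Claim~\ref{cla:composition}.
At least $d^{1-(3/k)(k/6)}=h_0$ parts remain, and we coarsen to exactly $h_0$ parts.
The factor $\eta$ is at most $\exp(-\lfloor k/6\rfloor/(120\delta k))$, which is below $1/560$ for small $\delta$.
\end{proof}

\subsection{Amplification}

The constants in Corollary~\ref{cor:base} come from compactness, and we have no control over them.
We use the corollary for a single size only, and obtain larger sizes with polynomial $B$ by an explicit recursion.

\begin{claim}\label{cla:graphs}
Let $(d,N)$ be $(\eta,s,B)$-mergeable, and let $G_1,\ldots,G_M$ be graphs on $d$ modes with $\|G_b\|\leq W$.
Then $\Kron_bT_{G_b}$ is a sum of at most $(W+d^2+2)^{BM}$ tensors $\Kron_bT_b$, each with a partition $\cP$ into $N$ parts such that
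$\rms_b\|T_b\|_\cP\leq\eta\rms_b\|G_b\|+2Bd^2$.
\end{claim}
\begin{proof}
$T_{G_b}$ is a restriction of the $s$-th Kronecker power of the tensor of $\lceil G_b/s\rceil$,
and this graph has load at most $\|G_b\|/s+d^2$.
\end{proof}

\begin{lemma}\label{lem:extension}
If $(d,d/h)$ is $(\eta_1,s_1,B_1)$-mergeable and $(h^2,h)$ is $(\eta_2,s_2,B_2)$-mergeable, and $\eta=2\eta_1+8\eta_2\leq1$,
then $(dh,d)$ is $(\eta,dh,B)$-mergeable with $B=(dh)^{O(1)}(B_1+B_2)$.
\end{lemma}
\begin{proof}
Let $V=\{1,\ldots,d\}\times\{1,\ldots,h\}$ and $s=dh$.
We round all weights up to integers.
The rounding and the additive terms in Claim~\ref{cla:graphs} contribute at most $(dh)^{O(1)}(B_1+B_2)$ to every load below,
and we omit these contributions.

\emph{Stars.}
We center the star of $T_{b,i}$ at the $i$-th mode. Then the $b$-th block is a restriction of $T_{G_b}$ for a graph $G_b$.
The degrees of the modes as leaves, and their degrees as centers, each contribute at most $s\rms_i\|T_{b,i}\|$ to the load. So
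\[
\|G_b\|\leq2s\rms_i\|T_{b,i}\| .
\]

\emph{Routing.}
Let $\bar G_b$ be the graph on $\{1,\ldots,d\}$ obtained by forgetting the second coordinate and deleting loops.
Then $\|\bar G_b\|\leq\|G_b\|$.
Split each edge between $(a,x)$ and $(a',x')$ into $h$ equal parts, and route the $z$-th part along
\[
(a,x),\ (a,z),\ (a',z),\ (a',x').
\]
The first and last steps form a graph $G_b^{\mathrm v}$.
Its degree at $(a,z)$ is at most the old degree plus the mean of the old degrees over $\{a\}\times\{1,\ldots,h\}$,
so $\|G_b^{\mathrm v}\|\leq2\|G_b\|$.
The middle steps form a copy of $\bar G_b/h$ in each layer $z$.
We regard this copy as $h$ copies of $\bar G_b/h^2$, indexed by $j$.

\emph{Merging in the layers.}
Apply Claim~\ref{cla:graphs} for $(d,d/h)$ to these $Mh^2$ graphs, and fix a summand.
It consists of a partition $\cP$ of $\{1,\ldots,d\}$ into parts of size $h$, and of tensors $H_{b,z,j}$ on the layers with
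\[
\rms_{b,z,j}\|H_{b,z,j}\|_\cP\leq\eta_1h^{-2}\rms_b\|G_b\| .
\]
The tensor $H_{b,z,j}$ is the image of a core tensor under one linear map for each part $R\in\cP$,
where the core has a mode of dimension $\rk_R(H_{b,z,j})$ for $R$.
Place this mode at $(R_j,z)$, where $R_j$ is the $j$-th element of $R$.
There we apply the linear map and distribute the result along a star inside $R\times\{z\}$.
Thus
\[
\Kron_{z,j}H_{b,z,j}\leq C_b\boxtimes T_{G_b^{\mathrm s}},
\]
where $C_b$ is the product of the cores and $G_b^{\mathrm s}$ is the sum of the stars.
Every mode in $V$ receives exactly one core mode. Hence $\|C_b\|\leq h^2\rms_{z,j}\|H_{b,z,j}\|_\cP$,
and $\rms_b\|C_b\|\leq\eta_1\rms_b\|G_b\|$.
If $\deg$ denotes degrees in $\bar G_b$ and $a\in R$, then the degree of $(a,z)$ in $G_b^{\mathrm s}$ is at most
$\deg(a)/h+\sum_{a'\in R}\deg(a')/h^2$. So $\|G_b^{\mathrm s}\|\leq2\|G_b\|$.

\emph{Merging in the regions.}
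The graph $G_b^{\mathrm v}+G_b^{\mathrm s}$ has load at most $4\|G_b\|$.
It has no edges between different \emph{regions} $R\times\{1,\ldots,h\}$, and each region has $h^2$ modes.
Apply Claim~\ref{cla:graphs} for $(h^2,h)$ to the $Md/h$ graphs on the regions.
Each summand gives a partition $\cQ$ of $V$ into $d$ parts, and a tensor $T_b'$ for each $b$, which is the product over the regions.
A load on $V$ is $d/h$ times the root mean square of the loads on the regions, both for single modes and for $\cQ$.
Therefore $\rms_b\|T_b'\|_\cQ\leq4\eta_2\rms_b\|G_b\|$, and
\[
\rms_b\|C_b\boxtimes T_b'\|_\cQ\leq(\eta_1+4\eta_2)\rms_b\|G_b\|\leq\eta\,s\rms_{b,i}\|T_{b,i}\| .
\]
Both applications of Claim~\ref{cla:graphs} have at most $M(dh)^{O(1)}$ graphs of load at most $(W+2)(dh)^{O(1)}$.
This gives the bound on the number of summands.
\end{proof}

\begin{theorem}\label{thm:merging}
Assume that $\omega<3/\sqrt2$, and let $h_j=h_0^{2^j}$. There are $\varepsilon_0,c>0$ such that for every $j$
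the pair $(h_j^2,h_j)$ is $(\eta_j,s_j,B_j)$-mergeable with $\eta_j\leq h_j^{-\varepsilon_0}$ and $B_j\leq h_j^c$.
\end{theorem}
\begin{proof}
Let $h=h_j$. Lemma~\ref{lem:extension} gives the factor $10\eta_j$ for $(h^3,h^2)$, and then the factor $28\eta_j$ for $(h^4,h^3)$,
with $s=h^3$ and $s=h^4$, respectively. By Claim~\ref{cla:composition}, the pair $(h^4,h^2)$ is mergeable with
\[
\eta_{j+1}=280\,\eta_j^2,\qquad B_{j+1}\leq h_j^{O(1)}B_j .
\]
Starting from Corollary~\ref{cor:base} we get $280\,\eta_j=2^{-2^j}=h_j^{-1/\log h_0}$.
Since $h_0\cdots h_{j-1}\leq h_j$, we also get $B_j\leq h_j^{O(1)}B_0$.
\end{proof}

\begin{remark}\label{rem:effective}
The decompositions in Theorem~\ref{thm:merging} can be computed.
Corollary~\ref{cor:base} uses finitely many restrictions between integer tensors.
By the Nullstellensatz they can be chosen over one number field, and we hard-wire them.
All other steps are Kronecker products, Gaussian elimination, and comparisons of loads
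(for which we round logarithms up, at the cost of a larger $B$).

Let the inputs be graph tensors with $W\leq h_j^{O(1)}$.
On passing from level $i+1$ to level $i$ of the recursion, the number of blocks and the bound $W$ grow by a factor $h_i^{O(1)}$,
and there is a constant number of recursive calls per summand.
So each block of a summand is obtained in $h_j^{O(1)}$ steps of linear algebra on arrays with $2^{h_j^{O(1)}}$ entries.
Each step multiplies the bit lengths by at most $2^{h_j^{O(1)}}$.
Hence the summands can be listed, each as $M$ explicit arrays, in time $M^{O(1)}2^{h_j^{O(1)}}$ per summand.
\end{remark}

\section{Width and counting}\label{sec:conclusion}

\begin{proposition}\label{pro:networks}
Assume that $\omega<3/\sqrt2$. There is an $\varepsilon>0$ with the following property.
If $G$ is a graph on $n$ modes with weighted degrees at most $\Delta\geq1$, then $T_G$ is a sum of $2^{O(\Delta n^{1-\varepsilon})}$ tensors,
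each of which is a tensor product of tensors on disjoint sets of $O(n^{1-\varepsilon})$ modes.
\end{proposition}
\begin{proof}
Let $\delta>0$ be a small constant, and assume that $n$ is large, since otherwise $T_G$ itself is a single such product.
Choose $h=h_j$ with $n^{\delta/2}<h\leq n^\delta$, let $d=h^2$, and let $\eta,s,B$ be as in Theorem~\ref{thm:merging}.
Group the modes into $d$ classes of size at most $2n/d$.
With the classes as modes, $T_G$ is a restriction of the tensor of the quotient graph $\bar G$, and $\|\bar G\|\leq2\Delta n$.

Let $M=\lfloor n/(Bsd^3)\rfloor$, which is positive for small $\delta$.
The tensor of $\bar G$ is a restriction of the $Ms$-th Kronecker power of the tensor of $\lceil\bar G/(Ms)\rceil$.
This graph has load at most
\[
W=2\Delta n/(Ms)+d^2=O(\Delta Bd^3).
\]
Definition~\ref{def:mergeable} gives $(W+2)^{BM}=2^{O(\Delta n/d)}$ summands $\Kron_bT_b$, each with a partition $\cP$ such that
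\[
\sum_b\sum_{S\in\cP}\log\rk_S(T_b)\leq M(\eta sW+B)=O(\eta\Delta n+n/d).
\]
Each $T_b$ is a sum of at most $\prod_S\rk_S(T_b)$ tensor products over the parts of $\cP$, and each part contains $O(n/h)$ original modes.
Expanding proves the statement with $\varepsilon=\delta\min\{\varepsilon_0,1\}/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(1) By \cite[\S5]{Ike26}, $\hXi_{n,d}$ is the sum of $d!$ matrices $\hXi_{n,d,\pi}$ with $n^4$ entries each.
An entry is a set-multilinear polynomial in $d$ sets of at most $n^4$ variables.
It is a sum over $2(d-1)$ indices in $\{1,\ldots,n\}$.
Each index occurs in two of the variable sets, and each variable set involves at most four of the indices.
So the entry is a restriction of $T_G$ for a graph on $d$ modes with $\Delta=4\lceil\log2n\rceil$.
We apply Proposition~\ref{pro:networks}.
A factor on $O(d^{1-\varepsilon})$ modes has $n^{O(d^{1-\varepsilon})}$ monomials, and its width is at most this number.
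The width of a product is at most the largest width of a factor, and width is subadditive under sums \cite[\S3]{Ike26}.
This proves the bound.

(2) Introduce a mode for each clause, and for each variable a path with one mode per occurrence.
Join each occurrence to its clause. This is a graph $G$ on $n=O(m)$ modes with $\Delta=3$.
The number of satisfying assignments is the value of $T_G$ on the truth tables of the clauses and on the equality constraints at the occurrences.

In the proof of Proposition~\ref{pro:networks} we have $W\leq h^{O(1)}$.
If $\delta$ is small, then by Remark~\ref{rem:effective} each summand can be produced in time $2^{O(\sqrt n)}$,
with numbers of bit length $2^{O(\sqrt n)}$, and so can the expansions of its blocks.
A factor of one of the final tensor products is given as a Kronecker product of $M$ explicit arrays.
We evaluate it by running through the $2^{O(n^{1-\varepsilon})}$ assignments to the edges at its modes.
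For $\varepsilon\leq1/2$ the total time is $2^{O(m^{1-\varepsilon})}$.
\end{proof}

\begin{remark}
The value of $\varepsilon$ is not explicit, because Lemma~\ref{lem:gain} and Theorem~\ref{thm:duality} rest on compactness.
The hypotheses in Corollary~\ref{cor:main} serve only to produce the five points in the proof of Lemma~\ref{lem:gain}.
By Proposition~\ref{pro:fivepoint}, the bound $\omega\geq3/\sqrt2$ would follow unconditionally from a single spectral metric
in which $\mu(a,b)$, the $\mu(p_i,p_j)$, and the $\mu(a,p_i)=\mu(b,p_i)$ are in the ratio $1:\sqrt8:\frac32$.
\end{remark}

\end{document}
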